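# Stable polynomials and Bridgeland stability conditions in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Chunyi Li's conjecture that on $\mathbb P^n$, and on every polarized abelian variety, each degree $n$ polynomial with all roots in the upper half-plane is the central charge of a stability condition. This gives sharp Bogomolov–Gieseker inequalities involving all Chern characters. We prove a large volume version on every smooth projective variety. For every abelian variety we exhibit a contractible component of the stability manifold that is preserved by all derived equivalences, and we deduce the Fourier–Mukai equivalences of hearts predicted by Piyaratne.

## 1. Introduction

Let $X$ be a smooth complex projective variety of dimension $n$ with an ample divisor $H$. Let $\mathcal N(X)$ be its numerical Grothendieck ring. We identify classes with their Chern characters. For a complex polynomial $p=\sum_{k\le n}a_kz^k$, put
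$$Z_p(E)=\frac1{H^n}\sum_k k!\,a_k\,H^{n-k}\mathrm{ch}_k(E),\qquad\text{so that}\quad Z_p(e^{zH})=p(z).$$
These are all the linear forms on the lattice $\Lambda_H$ of vectors $(H^{n-k}\mathrm{ch}_k)_k$. The usual central charge is $Z_{B+i\omega}=-\int e^{-B-i\omega}\mathrm{ch}$. For $B+i\omega=wH$ it corresponds, up to a positive factor, to $-(z-w)^n$.

Let $\mathbb H$ be the upper half-plane. For $d\geq0$ we use two sets of polynomials.

- $\mathcal R_d$ consists of the polynomials of degree $n$ whose roots all satisfy $\operatorname{Im}z>d$.
- $\mathcal S_d$ consists of the $p\in\mathcal R_0$ such that the roots of every nonzero real linear combination of $\operatorname{Re}p$ and $\operatorname{Im}p$ are more than $d$ apart.

A *standard family* over one of these sets is a continuous family of stability conditions $\sigma_p$ on $D^b(X)$, indexed by its monic members, such that $\sigma_p$ has central charge $-Z_p$ and $\sigma_p\otimes\mathcal O(H)=\sigma_{p(z-1)}$. The action of $\mathbb C$ then supplies the non-monic members.

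Li [Li1, Conjecture 1.1] conjectured that a standard family over $\mathcal R_0$ exists on $\mathbb P^n$ and on abelian varieties. He states this in terms of interlacing real roots, and the Hermite–Biehler theorem translates between the two forms. For threefolds the statement is a form of the Bayer–Macrì–Toda conjecture [BMT, BMS]. It fails for general $X$, where Li proposes a weaker version depending on a parameter $d$. We take that version in the form of a standard family over $\mathcal S_d$.

### Previous results

Li's conjecture was known for curves and surfaces, and for certain threefolds, including $\mathbb P^3$ [Ma] and abelian threefolds [MP, BMS, Pi]. Components of the stability manifold were described for abelian surfaces [Br2], for polarized abelian threefolds [BMS, FLZ], and for the cube of a generic elliptic curve [HS].

In arbitrary dimension, Liu [Liu] constructed stability conditions on products of curves. In positive genus they are determined by their central charge and the phase of points [LMPSZ]; that paper asks which central charges occur. Li [Li2] realized the polynomials $(z-w)^n$ on $\mathbb P^n$ and deduced that stability conditions exist on every smooth projective variety. These have mass-Hom bounds [L+] and full support [Ch]. Inequalities for $\mathrm{ch}_3$ on general varieties are proved in [CF, LLPZ]. Exact large volume charges on Calabi–Yau threefolds are treated in [OA].

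### Results

**Theorem A.** *Let $X$ be $\mathbb P^n$ or an abelian variety of dimension $n$, and let $H$ be ample. There is a standard family over $\mathcal R_0$.*

*Moreover, let $E$ be $\sigma_p$-semistable of phase $\phi$, and let $t_1,\dots,t_n\in\mathbb R\cup\{\infty\}$ be the roots of $\operatorname{Im}(e^{-i\pi\phi}p)$. Then there are $a_1,\dots,a_n\geq0$ such that*
$$\frac{Z_f(E)}{Z_p(E)}=\sum_j a_j\,\frac fp(t_j)\qquad\text{for all $f$ with }\deg f\le n.\tag{1.1}$$

Li showed that (1.1) follows from his conjecture; we include a short proof. It is sharp on abelian varieties, where the semihomogeneous bundles with character proportional to $e^{tH}$ give the extreme cases.

For example, take the charge $Z_{i\omega}$ with $\omega\in\mathbb R_{>0}H$, an object $E$ of phase $1$, and $f=z\operatorname{Im}p$. For $n=3$ we get $\mathrm{ch}_3(E)\geq\frac{\omega^2}{18}\mathrm{ch}_1(E)$, the Bayer–Macrì–Toda inequality for $E[-1]$. For $n=4$ we get $\mathrm{ch}_4(E)\geq\frac{\omega^2}{12}\mathrm{ch}_2(E)$.

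A stability condition has a *mass-Hom bound* [HLR] if for each $K$ there is a constant $M_K$ with $\sum_i\dim\operatorname{Hom}^i(K,E)\le M_K\,m(E)$ for all $E$, where $m$ is the mass. As observed in [Ch], this implies the support property on all of $\mathcal N(X)$, since it bounds $|\chi(K,E)|$.

**Theorem B.** *For every $(X,H)$ there is a $d$ such that standard families exist over $\mathcal R_d$ and over $\mathcal S_d$. More generally, for every $\gamma\in\mathcal N(X)_{\mathbb C}$ of rank one there is such a family over some $\mathcal R_d$ with central charges $E\mapsto-Z_p(\gamma E)$. All these stability conditions have mass-Hom bounds.*

For an abelian variety $A$, let $\operatorname{Stab}(A)$ be the stability manifold for the lattice $\mathcal N(A)$. Let $\operatorname{Stab}^\circ(A)$ be the subset of stability conditions with a mass-Hom bound.

**Theorem C.** *Let $A$ be an abelian variety of dimension $n$.*

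1. *A point of $\operatorname{Stab}^\circ(A)$ is determined by its central charge and the phase of skyscraper sheaves.*
2. *$\operatorname{Stab}^\circ(A)$ is a contractible connected component of $\operatorname{Stab}(A)$. Every equivalence $D^b(A)\simeq D^b(A')$ maps it onto $\operatorname{Stab}^\circ(A')$.*
3. *For all $B,\omega\in\mathrm{NS}(A)_{\mathbb R}$ with $\omega$ ample, it contains a unique $(Z_{B+i\omega},\mathcal P_{B+i\omega})$ in which skyscrapers have phase $1$.*
4. *$Z_p$ is the central charge of a point of $\operatorname{Stab}^\circ(A)$ if and only if $p\in\mathcal R_0$. These points form a connected component of the stability manifold for $\Lambda_H$, isomorphic to $\mathbb C\times\operatorname{Sym}^n\mathbb H$.*
5. *Let $\Phi:D^b(A)\to D^b(A')$ be an equivalence whose kernel is a vector bundle, with $c_1/\mathrm{rk}$ equal to $D$ along $A$ and $D'$ along $A'$. Let $\ell,\ell'$ be ample classes that correspond as in [Pi, Theorem 3.1]. Then for all $u\in\mathbb H$,*
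$$\Phi\big(\mathcal P_{-D+u\ell}(\phi)\big)=\mathcal P_{D'-\ell'/u}\big(\phi-\tfrac n\pi\arg u\big).$$

When $\arg u=k\pi/n$, part 5 says that $\Phi[k]$ identifies the two hearts $\mathcal P((0,1])$. This is the equivalence predicted in [Pi, Conjecture 4.2], for the hearts of part 3. Piyaratne proposed to construct the hearts by a specific sequence of tilts. Section 7 shows that this construction fails for $n\geq25$, so it has to be replaced. We do not give another description by tilting. We also do not exclude components of $\operatorname{Stab}(A)$ without a mass-Hom bound; conjecturally there are none [HLR].

Everything rests on Theorem 3.1, which answers the question of [LMPSZ] for powers of an elliptic curve with their natural lattice. The main new tool is Lemma 2.2(b): a complex disc of stability conditions forces a sharp inequality on semistable objects. We apply it to discs of product stability conditions, and reach all others by deformations with constant imaginary part.

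## 2. Tools

### 2.1 Conventions and quoted results

All stability conditions $\sigma=(Z,\mathcal P)$ satisfy the support property for some quotient lattice of $\mathcal N(X)$. Functors are derived, and $h^*(E)=\sum_i\dim H^i(X,E)$.

The mass is $m(E)=\sum|Z(E_i)|$, summed over the Harder–Narasimhan (HN) factors. The *support constant* $c(\sigma)$ is the least $c$ with $\|E\|\le c\,m(E)$ for all $E$. It is locally bounded in $\sigma$.

A path of central charges *lifts* if it underlies a path of stability conditions starting at the given one. Lifts are unique and depend continuously on parameters.

**(F1)** [Br1; Bay, Theorem 1.2] Let $Q$ be a quadratic form that is nonnegative on $\sigma$-semistable objects. A path $Z_t$ starting at $Z$, with $Q$ negative definite on each $\ker Z_t$, lifts, and $Q$ stays nonnegative on semistable objects. In particular, every $Z'$ with $\|Z'-Z\|<1/c(\sigma)$ is a central charge, and a lift can be continued as long as its support constants stay bounded.

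**(F2)** [Po, Theorem 3.5.1; FLZ, Theorem 1.1] The group $\operatorname{Pic}^0(X)$ fixes every stability condition. On an abelian variety so do translations, and all skyscrapers are stable of the same phase. Hence their images under derived equivalences are also stable.

**(F3)** [Po, §2; Li2, §3] Let $f:Y\to X$ be a finite morphism of smooth projective varieties.

- If $\sigma$ on $X$ satisfies $f_*\mathcal O_Y\otimes\mathcal P(\phi)\subset\mathcal P(\geq\phi)$ for all $\phi$, there is a stability condition $f^\sharp\sigma$ on $Y$ with charge $Z\circ f_*$ and slices $\{E:f_*E\in\mathcal P(\phi)\}$.
- If $f$ is surjective and $\sigma$ on $Y$ satisfies $f^*f_*\mathcal P(\phi)\subset\mathcal P(\le\phi)$ for all $\phi$, there is a stability condition $f_\sharp\sigma$ on $X$ with charge $Z\circ f^*$ and slices $\{E:f^*E\in\mathcal P(\phi)\}$.

Both operations are continuous, because they do not increase the distance between slicings.

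**(F4)** [LMPSZ, §2.2] Two stability conditions with the same central charge, whose slicings are at distance at most $1$, are equal.

If the HN factors $E_i$ of $E$ have phases $\phi_i$, put
$$\mu_a(E)=\sum_{a<\phi_i\le a+1}|Z(E_i)|\sin\pi(\phi_i-a).$$
This is $\operatorname{Im}(e^{-i\pi a}Z)$ evaluated on the zeroth cohomology object of $E$ for the heart $\mathcal P((a,a+1])$. By the long exact sequence, $\mu_a$ is subadditive in exact triangles. Hence so is $m=\frac\pi2\int_{\mathbb R}\mu_a\,da$ (cf. [Ik]).

### 2.2 Deformation lemmas

**Lemma 2.1.** *Let $\sigma_t$, $0\le t\le1$, be a path with $Z_t$ smooth in $t$. The bounds in (a) and (b) are assumed for all $t$ and all $\sigma_t$-semistable $E$.*

*(a) If $\kappa_1\le\operatorname{Re}\big(\dot Z_t(E)/Z_t(E)\big)\le\kappa_2$, then $e^{\kappa_1}m_0\le m_1\le e^{\kappa_2}m_0$.*

*(b) If $\kappa_1\le\operatorname{Im}\big(\dot Z_t(E)/Z_t(E)\big)\le\kappa_2$, then $\mathcal P_0(\phi)\subset\mathcal P_1([\phi+\frac{\kappa_1}\pi,\phi+\frac{\kappa_2}\pi])$.*

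*(c) If $\operatorname{Im}Z_t$ is constant, then so is $\mathcal P_t(1)$.*

*Proof.* (a) Let $F_i$ be the $\sigma_t$-HN factors of $F$. For $s$ near $t$, the $\sigma_s$-HN filtration of $F$ refines this one. So $m_s(F)\geq\sum|Z_s(F_i)|$, with equality at $s=t$. The lower right derivative of the continuous function $m_t(F)$ is therefore at least $\kappa_1m_t(F)$. This gives the first inequality. Reversing the path gives the second.

(b) Take $s>t$ so close that the slicings are at distance less than $1/4$. Let $E\in\mathcal P_t(\phi)$, let $G\to E$ be its first $\sigma_s$-HN factor, and let $G'$ be the cone. Then $G'[-1]\in\mathcal P_t(<\phi)$, so
$$G\in\mathcal P_t\big((\phi-\tfrac12,\phi]\big).\tag{2.1}$$
Since $G$ is $\sigma_s$-semistable, $\arg(Z_s(G)/Z_t(G))\le\kappa_2(s-t)+O((s-t)^2)$. The error is uniform by the support property. Thus $\phi_s^+(E)\le\phi+\frac{\kappa_2}\pi(s-t)+O((s-t)^2)$. Now sum over finer and finer partitions of $[0,1]$. The lower bound follows in the same way from the last HN factor.

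(c) For $\phi=1$, (2.1) gives $\operatorname{Im}Z_s(G)=\operatorname{Im}Z_t(G)\geq0$, so $\phi^+_s(E)\le1$. Dually $\phi_s^-(E)\geq1$. The roles of $s$ and $t$ can be exchanged. ∎

By (a), the masses at two points of one connected component are comparable. So having a mass-Hom bound is a property of components.

**Lemma 2.2 (disc lemma).** *Let $Z,W$ be complex-valued linear forms on the lattice.*

*(a) Let $\sigma$ have charge $a_0Z+b_0W$ with $|b_0|<|a_0|$, and suppose $|W|\le|Z|$ on $\sigma$-semistable objects. Then every path $a_tZ+b_tW$ with $|b_t|<|a_t|$ lifts, and $|W|\le|Z|$ holds on semistable objects all along it.*

*(b) Let $(\sigma_u)_{|u|<\rho}$ be a continuous family with charges $Z+uW$. If $E$ is semistable for some $\sigma_u$, then $\rho|W(E)|\le|Z(E)|$.*

*Proof.* (a) The form $Q=|Z|^2-|W|^2$ is nonpositive on $\ker(a_tZ+b_tW)$, and vanishes there only on $\ker Z\cap\ker W$. A support form $Q_0$ for $\sigma$ is negative definite on this last subspace. By compactness, $Q+\epsilon Q_0$ is negative definite on all the kernels along a compact path, for all small $\epsilon>0$. Apply (F1) and let $\epsilon\to0$.

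(b) Call $-Z(E)/W(E)\in\mathbb P^1$ the *zero* of a semistable object $E$. Call an open round disc $\Delta\subset\{|u|<\rho\}$ *clear* if, for all $u\in\Delta$, no $\sigma_u$-semistable object has its zero in $\Delta$.

It suffices to check this at one $u\in\Delta$: apply (a) to $Z+u_0W$ and $r_0W$, where $u_0$ and $r_0$ are the centre and radius of $\Delta$. By the support property, every point is therefore the centre of a clear disc.

Let $\Delta=\{|u|<r\}$ be the largest clear disc centred at $0$, and suppose $r<\rho$. Then some $u_*$ with $|u_*|=r$ lies in the closure of the set of zeros of $\sigma_0$-semistable objects. Choose a clear disc $\Delta'$ centred at $u_*$.

The open set $\Delta\cup\Delta'$ contains the closed disc with diameter $[0,u_*]$, hence a slightly larger open disc $\Delta''$. Pick $u\in\Delta\cap\Delta'\cap\Delta''$. No $\sigma_u$-semistable object has its zero in $\Delta\cup\Delta'$, so $\Delta''$ is clear. But $\Delta''$ contains both $0$ and $u_*$, a contradiction. ∎

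The next lemma is in the spirit of Li's real reduction [Li1].

**Lemma 2.3.** *Suppose $\operatorname{Im}(W/Z)\geq0$ on the semistable objects of $\sigma=(Z,\mathcal P)$. Then the path*
$$(1-s)\operatorname{Re}Z+s\operatorname{Im}W+i\operatorname{Im}Z,\qquad0\le s<1,$$
*lifts, and $\mathcal P(1)$ is constant along it.*

*Proof.* For $\lambda>0$, the form $Q=|Z|^2-c(\sigma)^{-2}\|\cdot\|^2+\lambda\operatorname{Im}(W\bar Z)$ is nonnegative on semistable objects. On $\ker(Z+t\operatorname{Im}W)$ it equals $(t^2-\lambda t)(\operatorname{Im}W)^2-c(\sigma)^{-2}\|\cdot\|^2$. This is negative definite for $0\le t\le\lambda$. So $Z+t\operatorname{Im}W$ lifts for all $t\geq0$. Divide the real part by $1+t$ using the $\widetilde{\mathrm{GL}}_2^+(\mathbb R)$-action, and apply Lemma 2.1(c). ∎

### 2.3 Twisting by line bundles

**Lemma 2.4.** *Let $a:X\to A$ be a morphism to an abelian variety of dimension $g$, and let $L$ be ample on $A$. Every stability condition on $X$ satisfies $\mathcal P(\phi)\otimes a^*L^{-1}\subset\mathcal P([\phi-g,\phi])$.*

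*Proof.* Let $K$ be the Fourier–Mukai transform of a vector bundle $V$ on $\hat A$. Let $E,G$ be semistable with $\phi(G)>\phi(E)$. Then
$$\operatorname{RHom}(G,E\otimes a^*K)=R\Gamma(\hat A,\mathcal F\otimes V),$$
where $\mathcal F$ is a perfect complex with derived fibres $\operatorname{RHom}(G,E\otimes a^*\xi)$ for $\xi\in\operatorname{Pic}^0(A)$. By (F2) these fibres lie in degrees $\geq1$. Hence so does $\mathcal F$, and $\operatorname{Hom}(G,E\otimes a^*K)=0$.

Both $L^{-1}$ and $L[-g]$ are transforms of vector bundles. The first gives the upper bound. The second gives the lower bound by adjunction. ∎

For curves, compare [Li2, §2].

**Lemma 2.5.** *Let $L$ be very ample. There are a finite set $J\subset\mathbb Z$ and a constant $M_0$ such that, for every stability condition and all $E,K$,*
$$m(E\otimes K)\le M_0\sum_{j\in J}h^*(K\otimes L^j)\,m(E\otimes L^j).$$

*Proof.* By [Or, Theorem 4], the structure sheaf of the diagonal is a direct summand of an iterated extension of shifts of the sheaves $L^j\boxtimes L^j$. Apply the corresponding integral functors to $K$, tensor with $E$, and use subadditivity of mass. ∎

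Call $\sigma$ *$L$-regular* if $\mathcal P(\phi)\otimes L^{-1}\subset\mathcal P([\phi-1,\phi])$ for all $\phi$. By adjunction this is equivalent to $\mathcal P(\phi)\otimes L\subset\mathcal P([\phi,\phi+1])$ for all $\phi$. The following is essentially due to Li [Li1].

**Proposition 2.6.** *Let $L$ be very ample. Skyscrapers are semistable for every $L$-regular stability condition. Two $L$-regular stability conditions coincide if they have the same charge and give each skyscraper the same phase.*

*Proof.* By (F3), an $L$-regular stability condition restricts to an $L$-regular one on each smooth $D\in|L|$. Such divisors pass through every point. Restricting repeatedly down to dimension zero proves the first claim.

We prove the second claim by induction on the dimension, the case of dimension zero being clear. So $\sigma$ and $\sigma'$ agree on each smooth $D$.

Let $E\in\mathcal P(\phi)$ and $F\in\mathcal P'(\psi)$ with $\phi>\psi+1$. For $j\geq0$, the object $F\otimes L^{-j}\otimes\mathcal O_D$ lies in $\mathcal P'(\le\psi+1)$. It is pushed forward from $D$, so it also lies in $\mathcal P(\le\psi+1)$. Thus the equation of $D$ induces isomorphisms
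$$\operatorname{Hom}(E,F\otimes L^{-j-1})\xrightarrow{\ \sim\ }\operatorname{Hom}(E,F\otimes L^{-j}),\qquad j\geq0.$$
For $j\gg0$ the right side is dual to $H^0(\mathcal G\otimes L^j)$, where $\mathcal G=\mathcal H^n(F^\vee\otimes E\otimes\omega_X)$. So the equation of every smooth $D$ gives an isomorphism $\mathcal G\to\mathcal G\otimes L$. By Nakayama's lemma $\mathcal G=0$, and hence $\operatorname{Hom}(E,F)=0$.

By symmetry the slicings are at distance at most $1$. Apply (F4). ∎

## 3. Powers of an elliptic curve

Let $C$ be an elliptic curve and let $F_j\subset C^n$ be a fibre of the $j$-th projection. Let $v(E)$ be the Künneth component of $\mathrm{ch}(E)$ in
$$\Lambda_n=H^{\mathrm{ev}}(C,\mathbb Z)^{\otimes n}=\mathbb Z[F_1,\dots,F_n]/(F_1^2,\dots,F_n^2).$$
A linear form $Z$ on $\Lambda_n$ is the same as a multi-affine polynomial $P=Z\big(\prod(1+z_jF_j)\big)$. We write $P[E]$ or $P[v]$ for its values.

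Let $\mathbb D=\{\operatorname{Im}z\le0\}\cup\{\infty\}\subset\mathbb P^1$. Let $\mathcal U_n$ be the set of $P$ which, as sections of $\mathcal O(1,\dots,1)$, have no zero on $\mathbb D^n$. It is open. It is connected, as one sees by identifying $\mathbb D$ with the unit disc and scaling the variables.

By [Liu] and [LMPSZ, Theorems 1.1 and 4.5] (see also [Li2, §5]), the polynomial $-\prod(z_j-i)$ is the charge of a stability condition for $\Lambda_n$, and every stability condition is determined by its charge and the phase of skyscrapers.

**Theorem 3.1.** *The set of central charges of stability conditions on $C^n$ for $\Lambda_n$ is exactly $\mathcal U_n$. Hence the stability manifold is*
$$\{(P,\phi)\in\mathcal U_n\times\mathbb R:\ P[\mathcal O_x]\in\mathbb R_{>0}e^{i\pi\phi}\}.$$

*Proof.* Let $\mathcal V_n$ be the open set of central charges. By uniqueness, the semistable objects, the masses and the support constant $c(P)$ depend only on $P\in\mathcal V_n$, and every disc in $\mathcal V_n$ lifts. By (F1):

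$(\dagger)$ A limit of points of $\mathcal V_n$ with bounded support constants lies in $\mathcal V_n$.

Write $v=v_0+v_1F_n$ with $v_0,v_1\in\Lambda_{n-1}$. For $e=(a,b)\in\mathbb R^2$ put
$$\nu_e(v)=(bv_0-av_1)(a+bF_n).$$
Let $E$ be semistable of phase $\phi$ and class $v$. By Lemma 2.4, $E\otimes\mathcal O_{F_n}\in\mathcal P([\phi,\phi+1])$. This object has class $\nu_{(0,1)}v$. So
$$\operatorname{Im}\big(P[\nu_ev]/P[v]\big)\geq0\tag{3.1}$$
holds for $e=(0,1)$, and for every stability condition. Autoequivalences of the last factor act on $(v_0,v_1)$ through all of $\mathrm{SL}_2(\mathbb Z)$, and $g\nu_eg^{-1}=\nu_{ge}$. Hence (3.1) holds for all primitive $e\in\mathbb Z^2$, and by homogeneity and continuity for all $e\in\mathbb R^2$.

**Step 1: $\mathcal V_n\subset\mathcal U_n$.** Exterior products of stable sheaves on $C$ are stable by (F2). By the support property and density, $P\in\mathcal V_n$ has no zero on $(\partial\mathbb D)^n$.

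Fix $z_1,\dots,z_{n-1}\in\partial\mathbb D$. The remaining linear polynomial has a nonreal root $w$. At rational points (3.1) gives $\operatorname{Im}\frac1{z_n-w}\geq0$, so $w\in\mathbb H$. By continuity this always holds. The same is true for each of the other variables.

Suppose $P$ has no zero on $\mathbb D^k\times(\partial\mathbb D)^{n-k}$. As the other variables range over the connected set $\mathbb D^k\times(\partial\mathbb D)^{n-k-1}$, the root in $z_{k+1}$ never meets $\partial\mathbb D$. So it stays in $\mathbb H$. Induction on $k$ gives $P\in\mathcal U_n$.

We prove the reverse inclusion by induction on $n$, starting from $\mathcal V_0=\mathcal U_0=\mathbb C^*$. Write $z=z_n$.

**Step 2: $R\cdot(z-i)\in\mathcal V_n$ for all $R\in\mathcal U_{n-1}$.** The set of such $R$ is open and nonempty. By $(\dagger)$ and connectedness, it suffices to bound $c(P)$ in terms of $c(R)$ when $P=R\cdot(z-i)\in\mathcal V_n$.

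For a semistable class $v$ put $\alpha=R[v_1]$ and $\beta=R[v_0]$, so that $P[v]=\alpha-i\beta$. If $\zeta=b-ia$ has modulus $1$, then
$$\frac{P[\nu_ev]}{P[v]}=\frac{\zeta(b\beta-a\alpha)}{\alpha-i\beta}=\frac i2\Big(1-\zeta^2\,\frac{\alpha+i\beta}{\alpha-i\beta}\Big).$$
So (3.1) gives $|\alpha+i\beta|\le|\alpha-i\beta|$. That is, $\beta=0$ or $\operatorname{Im}(\alpha/\beta)\le0$.

By Lemma 2.2(a), the path $R\cdot(z-i+s)$, $0\le s\le1$, lifts and this inequality persists. Along it,
$$|\dot Z/Z|=\big|\beta/(\alpha+(s-i)\beta)\big|\le1.$$
The endpoint is the charge $E\mapsto P[E(F_n)]$. Lemma 2.1(a) gives $m(E(F_n))\le3m(E)$, and therefore $m(E\otimes\mathcal O_{F_n})\le4m(E)$, for all $E$.

By (F3), the stability condition restricts to $F_n\cong C^{n-1}$, where it has charge $R$. The restriction of $E$ to $F_n$ has class $v_0$. Thus $\|v_0\|\le4c(R)\,m(E)$.

The Fourier–Mukai transform of the last factor sends $(v_0,v_1)$ to $(v_1,-v_0)$. It multiplies $P$ by a unit scalar, so it preserves masses. Hence also $\|v_1\|\le4c(R)\,m(E)$.

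**Step 3: $\mathcal V_n=\mathcal U_n$.** Let $\mathcal K\subset\mathcal U_n$ be compact and invariant under unit scalars. By $(\dagger)$ and connectedness, it suffices to bound $c(P)$ on $\mathcal K\cap\mathcal V_n$.

Let $E$ be $P$-semistable. After rotating, we may assume it has phase $1$. Write
$$P=R\cdot(z-i)+S\cdot(z+i).$$
As $z$ ranges over $\mathbb D$, the ratio $(z+i)/(z-i)$ ranges over the closed unit disc. Hence $R\in\mathcal U_{n-1}$, and $|S/R|\le\theta$ on $\mathbb D^{n-1}$ for some $\theta\in(0,1)$ depending only on $\mathcal K$.

Let $\bar S$ be the polynomial with conjugate coefficients. On $(\partial\mathbb D)^{n-1}$ we have $|\bar S/R|=|S/R|$. By the maximum principle, $|\bar S/R|\le\theta$ on $\mathbb D^{n-1}$. So Step 2 gives
$$(R+u\bar S)(z-i)\in\mathcal V_n\qquad\text{for }|u|<1/\theta.\tag{3.2}$$

Put $P'=(R-\bar S)(z-i)$. The difference $P-P'=S(z+i)+\bar S(z-i)$ is real, so $\operatorname{Im}P'=\operatorname{Im}P$. Let $W=P\circ(\nu_{(1,0)}+\nu_{(0,1)})$. This operator sends $(v_0,v_1)$ to $(-v_1,v_0)$, so
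$$W=iR(z-i)-iS(z+i),\qquad\operatorname{Im}W=\operatorname{Re}P'.$$
By (3.1) and Lemma 2.3, $E$ is semistable for $(1-s)P+sP'$ for all $0\le s<1$. Since $P'\in\mathcal V_n$ and semistability is a closed condition, $E$ is $P'$-semistable.

Put $x=(R(z-i))[E]$ and $y=(\bar S(z-i))[E]$. Lemma 2.2(b), applied to the disc (3.2), gives $|y|\le\theta|x|$. Since $P[E]=x+\bar y$ and $P'[E]=x-y$, we obtain
$$\|v(E)\|\le c(P')\,|P'[E]|\le c(P')\,\frac{1+\theta}{1-\theta}\,|P[E]|.$$
As $P$ ranges over $\mathcal K$, the polynomial $P'$ ranges over a compact subset of $\mathcal V_n$. So $c(P')$ is bounded. ∎

**Corollary 3.2.** *For each of these stability conditions there is an $M$ with $h^*(E)\le M\,m(E)$ for all $E$.*

*Proof.* Since $\mathcal U_n$ is connected, the Poincaré transform $\Psi$ and the twists by $\mathcal O(\pm F_j)$ change masses by bounded factors. The Koszul resolution of $\mathcal O_0$ then bounds the mass of $\Psi(E)\otimes\mathcal O_0=R\Gamma(E)\otimes\mathcal O_0$ by a multiple of $m(E)$. ∎

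## 4. Projective space, and the inequalities

We descend to $\mathbb P^n$ by Li's method [Li2]. Let $h:C\to\mathbb P^1$ be the quotient by $\pm1$. Let $\pi:C^n\to\operatorname{Sym}^n\mathbb P^1=\mathbb P^n$ be the quotient by $\mathfrak W=\{\pm1\}^n\rtimes S_n$. Then $\pi^*\mathcal O(1)\equiv2\sum F_j$.

**Lemma 4.1** (Li). *The object $\pi^*\pi_*E$ is an iterated extension of objects $w^*E\otimes L^{-1}$, where $w\in\mathfrak W$ and $L$ is numerically a nonnegative integral combination of the $F_j$.*

*Proof.* The functor has kernel $\mathcal O_T$, where $T=\{(x,y)\}=C^n\times_{\mathbb P^n}C^n$. The projection $(x,y)\mapsto(x,y_1)$ maps $T$ flatly onto the divisor
$$\sum_j\big(\{y_1=x_j\}+\{y_1=-x_j\}\big)\subset C^n\times C.$$
Indeed, it is a base change of the flat map $C^n\to C\times\mathbb P^{n-1}$.

Order the components as written. The structure sheaf of the divisor is filtered by those of the components, each twisted down by its intersection with the earlier ones. On $\{y_1=\pm x_j\}\cong C^n$ this intersection is
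$$\sum_{k<j}\{h(x_k)=h(x_j)\}\equiv2\sum_{k<j}(F_k+F_j),$$
plus possibly $\{2x_j=0\}\equiv4F_j$. Over each component, $T$ is the product of $C$ with the analogous fibre product for $n-1$. Conclude by induction. ∎

**Proof of Theorem A for $\mathbb P^n$.** By rescaling $z$ we may take $H$ to be a hyperplane. For monic $p\in\mathcal R_0$, let $P$ be the symmetric multi-affine polynomial with $P(2z,\dots,2z)=p(z)$.

The Grace–Walsh–Szegő theorem [RS] says that a symmetric multi-affine polynomial with a zero in a closed polydisc $\mathbb D^n$ has a zero on its diagonal. Hence $P\in\mathcal U_n$.

Theorem 3.1 gives a stability condition with charge $-P$ and skyscrapers of phase $1$. It is $\mathfrak W$-invariant by uniqueness. By Lemmas 4.1 and 2.4, (F2) and (F3), we may apply $\pi_\sharp$ to it. The result has charge $-Z_p$. Continuity and equivariance under $\mathcal O(1)$ follow from the same properties on $C^n$. ∎

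The same proof, applied to $C^n\times C^N$ and a product of two symmetric polynomials, gives a continuous family $\Sigma_{p,q}$ on $\mathbb P^n\times\mathbb P^N$. Here $p,q$ are monic of degrees $n,N$ with roots in $\mathbb H$. It has the following properties.

- The charge sends $\mathcal O(a,b)$ to $-p(a)q(b)$.
- Twisting by line bundles translates $p$ and $q$.
- Skyscrapers are semistable of phase $1$.
- Each member satisfies a bound $h^*(E)\le M\,m(E)$. This follows from Corollary 3.2, because $E$ is a summand of $\pi_*\pi^*E$.

**Proof of (1.1), given a standard family over $\mathcal R_0$.** Put $\tilde p=e^{-i\pi\phi}p$ and $q=\operatorname{Im}\tilde p$. After rotating, the charge is $Z_{\tilde p}$ and $E\in\mathcal P(1)$.

The argument of $p$ increases strictly by $n\pi$ along $\mathbb R$, so $q$ has $n$ distinct roots $t_j\in\mathbb R\cup\{\infty\}$. The real functional $f\mapsto Z_f(E)/Z_{\tilde p}(E)$ kills $q$. So it equals $\sum a_j(f/\tilde p)(t_j)$ for some real $a_j$.

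Given any $b_1,\dots,b_n>0$, choose a real polynomial $r$ of degree at most $n$ with $(r/\tilde p)(t_j)=b_j$. No polynomial on the segment from $\tilde p$ to $r+iq$ has a root in $\mathbb R\cup\{\infty\}$. So the segment lies in $\mathcal R_0$ and lifts. By Lemma 2.1(c), $E$ still has phase $1$ at its end. Hence $\sum a_jb_j>0$. As the $b_j$ were arbitrary, all $a_j\geq0$. ∎

## 5. Proof of Theorem B

A *$\gamma$-family* is defined like a standard family, but with charges $E\mapsto-Z_p(\gamma E)$.

**Lemma 5.1.** *Let $(\sigma_p)$ be a $\gamma$-family over $\mathcal R_d$. If $E$ is $\sigma_p$-semistable and $\deg f\le n$, then $Z_f(\gamma E)/Z_p(\gamma E)$ lies in the convex hull of the values of $f/p$ on $\{\operatorname{Im}z\le d\}\cup\{\infty\}$.*

*Proof.* Suppose these values lie in a disc $|w-w_0|\le\rho$. Then $p+u(f-w_0p)\in\mathcal R_d$ for $|u|<1/\rho$. By Lemma 2.2(b), the ratio lies in the same disc. A compact convex set is the intersection of the discs that contain it. ∎

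Take $f=p'$, so that $f/p=\sum_j1/(z-w_j)$, where the $w_j$ are the roots of $p$. For $d'>d$, $p\in\mathcal R_{d'}$ and $E$ semistable, we get
$$\operatorname{Im}\frac{Z_{p'}(\gamma E)}{Z_p(\gamma E)}\geq0,\qquad\Big|\frac{Z_{p'}(\gamma E)}{Z_p(\gamma E)}\Big|\le\frac n{d'-d}.\tag{5.1}$$
This ratio is $\dot Z/Z$ along the path $p(z+s)$, which joins $\sigma_p$ to $\sigma_p\otimes\mathcal O(-H)$.

Until Step 3, assume that $L=\mathcal O(H)$ is very ample.

**Step 1: a $\gamma_0$-family for some $\gamma_0$.** Embed $X$ in $\mathbb P^N$ by $L$, and choose a finite linear projection $X\to\mathbb P^n$. Together they give an embedding $\iota:X\to Y=\mathbb P^n\times\mathbb P^N$. By the syzygy theorem, $\iota_*\mathcal O_X$ has a finite resolution by sums of line bundles whose term of degree zero is $\mathcal O_Y$.

Suppose all roots of $p$ and $q$ have imaginary part at least $b$. Then $p+up'$ has its roots in $\mathbb H$ for $|u|<b/n$, and similarly for $q$. By Lemmas 2.2(b) and 2.1(b), twisting by $\mathcal O(k,l)$ moves $\Sigma_{p,q}$-phases by at most $(n|k|+N|l|)/b$.

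Fix $b$ so large that this is at most $1$ for every line bundle in the resolution. Then $\iota_*\mathcal O_X\otimes\mathcal P(\phi)\subset\mathcal P(\geq\phi)$. So (F3) defines
$$\tau_p^0=\iota^\sharp\Sigma_{p,(z-ib)^N}\qquad\text{for monic }p\in\mathcal R_b.$$
By Grothendieck–Riemann–Roch, after dividing the charges by $N!\,H^n$, this is a $\gamma_0$-family with
$$\gamma_0=e^{-ibH}\,\mathrm{td}_X\,(\iota^*\mathrm{td}_Y)^{-1}.$$
Skyscrapers have phase $1$, and each member satisfies a bound $h^*(E)\le M\,m(E)$.

**Step 2: changing $\gamma_0$ to $\gamma$.** Call $\sigma$ *doubling* if $m(E\otimes L^{\pm1})\le2m(E)$ for all $E$. By Lemma 2.1(a), all members of a $\gamma$-family are doubling if $|Z_{p'}(\gamma E)|\le(\log2)\,m_p(E)$ for all $p$ and $E$.

For doubling $\sigma$, Lemma 2.5 gives $m(E\otimes K)\le M_K\,m(E)$ with $M_K$ independent of $\sigma$. Expand $\xi\in\mathcal N(X)_{\mathbb C}$ in a basis of classes of objects. We obtain a constant $M_1$, depending only on $(X,H)$, such that for every doubling $\sigma$ and every linear form $W$,
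$$|W(E)|\le\kappa\,m(E)\ \text{ for all }E\quad\Longrightarrow\quad|W(\xi E)|\le\kappa M_1\|\xi\|\,m(E)\ \text{ for all }E,\xi.\tag{5.2}$$

The class $\gamma/\gamma_0$ is unipotent. Choose $k$ so large that $\delta=\exp(\frac1k\log(\gamma/\gamma_0))-1$ satisfies $M_1\|\delta\|\le1/3$. Put $\gamma_j=\gamma_0(1+\delta)^j$, so that $\gamma_k=\gamma$. Then choose $d$ so large that $\epsilon=n/(d-b)$ satisfies
$$\epsilon\le\log2,\qquad2^k\epsilon M_1\|(1+\delta)^j\|\le\log2\quad(0\le j\le k).$$

For $p\in\mathcal R_d$, (5.1) gives $|Z_{p'}(\gamma_0E)|\le\epsilon\,m^0_p(E)$. So $\tau_p^0$ is doubling. Together with the bound on $h^*$, this gives a mass-Hom bound. Hence the family lies in the stability manifold for the full lattice $\mathcal N(X)$.

We construct by induction $\gamma_j$-families $\tau^j_p$ over $\mathcal R_d$ whose masses satisfy $m^0_p\le2^jm^j_p$. Suppose $\tau^j$ is given. By (5.2) for $\tau_p^0$,
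$$|Z_{p'}(\gamma_jE)|\le\epsilon M_1\|(1+\delta)^j\|\,m_p^0(E)\le(\log2)\,m^j_p(E).$$
So $\tau_p^j$ is doubling. By (5.2) for $\tau^j_p$, we get $|Z_p(\gamma_j\delta E)|\le\frac13m^j_p(E)$.

By Lemma 2.2(a), the segment from $-Z_p(\gamma_j\,\cdot)$ to $-Z_p(\gamma_{j+1}\,\cdot)$ lifts, and $|\dot Z/Z|\le1/2$ along it. Let $\tau_p^{j+1}$ be its endpoint. Masses change by a factor at most $e^{1/2}<2$. Continuity and equivariance follow from uniqueness of lifts. Thus $\sigma_p=\tau^k_p$ is a $\gamma$-family with mass-Hom bounds.

**Step 3: arbitrary ample $H$.** Replace $d$ by $d+2n$. By (5.1) and Lemma 2.1(b), all $\tau^j_p$ are then $L$-regular, so skyscrapers are semistable. They have charge $-1$, and consecutive slicings are at distance less than $1$. So they have phase $1$ at every stage.

If $H$ is only ample, apply the above to a very ample multiple and rescale $z$. The stability conditions $\sigma_p\otimes\mathcal O(H)$ and $\sigma_{p(z-1)}$ then coincide by Proposition 2.6.

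**Step 4: separated roots.** Take a standard family over $\mathcal R_d$ with $d>0$. Put $y=2d$ and $D=12ny$. We construct a standard family over $\mathcal S_D$.

Write a monic $p\in\mathcal S_D$ as $q-ir$ with $q,r$ real. Since $\arg p$ is strictly increasing on $\mathbb R$,
$$\frac rq=\sum_{j=1}^n\frac{c_j}{z-t_j},\qquad t_j\in\mathbb R,\quad c_j>0.$$
For $0<x\le D/2$, the function $r/q$ takes different values at $t_k\pm x$, by the definition of $\mathcal S_D$. The value at $t_k+x$ is the larger one for small $x$, hence also for $x=D/2$. This gives
$$c_k>\frac{D^2}4\sum_{j\neq k}\frac{c_j}{(t_k-t_j)^2}.\tag{5.3}$$

Put $p_0=q-iyq'$. Its roots solve $\sum_k\frac1{z-t_k}=\frac1{iy}$. On the circle $|z-t_j-iy|=y/2$ we have $|\frac1{z-t_j}-\frac1{iy}|\geq\frac1{3y}$, while the remaining terms contribute less than $\frac1{6y}$. By Rouché's theorem $p_0$ has one root $w_j$ inside each such circle. In particular $p_0\in\mathcal R_d$.

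Let $\Theta$ be the matrix with zero diagonal and off-diagonal entries
$$\Theta_{kj}=\frac{|t_j-w_j|^2}{|t_k-w_j|^2}\le\frac{9y^2}{(t_k-t_j)^2}.$$
By (5.3), $\Theta$ has operator norm at most $1/4$ for the norm $\max_k|x_k|/c_k$. So $(1+\Theta)^{-1}(c_k)_k$ has positive entries. Hence so does $\lambda=(1+\Theta)^{-1}(c_k-\kappa y)_k$ for some small $\kappa\in(0,1)$. Put
$$f=p_0\sum_j\frac{\lambda_j|t_j-w_j|^2}{y\operatorname{Im}w_j}\cdot\frac1{z-w_j}.$$
Since $p_0(t_k)=-iyq'(t_k)$, we find $\operatorname{Re}f(t_k)=q'(t_k)(c_k-\kappa y)$. As $\deg f<n$, it follows that $\operatorname{Re}f=r-\kappa yq'$.

We have $\operatorname{Im}(f/p_0)\geq0$ on $\{\operatorname{Im}z\le d\}$. By Lemma 5.1, $\operatorname{Im}(Z_f/Z_{p_0})\geq0$ on $\sigma_{p_0}$-semistable objects.

Rotate $\sigma_{p_0}$ to have charge $Z_{ip_0}=Z_{yq'+iq}$, and apply Lemma 2.3 with $W=Z_{if}/(1-\kappa)$. At $s=1-\kappa$ the path reaches $Z_{r+iq}=Z_{ip}$. So the straight segment from $-Z_{p_0}$ to $-Z_p$ lifts.

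The map $p\mapsto p_0$ is continuous and commutes with translation. So the endpoints of these lifts form a standard family over $\mathcal S_D$. They lie in the component of $\sigma_{p_0}$, so they have mass-Hom bounds. ∎

## 6. Abelian varieties

Let $f:A\to A$ be an isogeny. Then $f_*\mathcal O_A$ is a sum of line bundles in $\operatorname{Pic}^0$, and $f^*f_*E$ is a sum of translates of $E$. By (F2) and (F3), both $f^\sharp\sigma$ and $f_\sharp\sigma$ always exist, and $f_\sharp f^\sharp\sigma$ has the same slicing as $\sigma$. Both operations preserve mass-Hom bounds, since every $K$ is a summand of $f^*f_*K$ and of $f_*f^*K$.

**Proposition 6.1.** *Let $L$ be symmetric and very ample, and let $\sigma\in\operatorname{Stab}^\circ(A)$. Let $[k]$ denote multiplication by $k$. Then $[k]^\sharp\sigma$ is $L$-regular for $k\gg0$.*

*Proof.* Lemma 2.5, with $E=\mathcal O_A$, and the mass-Hom bound show that twisting by a fixed $L^j$ changes $m_\sigma$ by a bounded factor. A second use of Lemma 2.5 gives
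$$m_\sigma(E\otimes K)\le M\,m_\sigma(E)\sum_{j\in J}h^*(K\otimes L^j).$$

Fix a smooth $D\in|L|$ and put $T=\mathcal O_D\oplus\mathcal O_D(D)$. Then $h^*([k]_*T\otimes L^j)=h^*(T\otimes L^{jk^2})=O(k^{2n-2})$. Write $m$ for the mass of $[k]^\sharp\sigma$. By the projection formula,
$$\sum_{x\in A[k]}m(E\otimes t_x^*T)=m_\sigma([k]_*E\otimes[k]_*T)\le M'k^{2n-2}\,m(E).$$
The sum has $k^{2n}$ terms. So if $k^2>M'$, then for every $E\neq0$ there is a translate $D'$ of $D$ with
$$m(E\otimes\mathcal O_{D'})<m(E),\qquad m(E\otimes\mathcal O_{D'}(D'))<m(E).\tag{6.1}$$

By Lemma 2.4, it remains to exclude pairs of semistable objects $E,G$ with $\phi(G)\le\phi(E)-\frac12$ and $\operatorname{Hom}(E\otimes L^{-1},G)\neq0$. By the support property, the masses of semistable objects take finitely many values below any bound. So if such a pair exists, we can choose one with $m(E)+m(G)$ minimal.

Suppose $m(E)\le m(G)$. Let $G'$ be the last HN factor of $E\otimes L^{-1}$. Then $\phi(G')\le\phi(G)$, so $(E,G')$ is another such pair. By (F2), $E(-D')$ has an HN factor with the same phase and mass as $G'$. Take $a=\phi(G')-\frac12$, so that $\mu_a(E)=0$. Then
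$$m(G')\le\mu_a(E(-D'))\le\mu_a(E\otimes\mathcal O_{D'}[-1])<m(E)\le m(G),$$
contradicting minimality.

If $m(G)\le m(E)$, replace $E$ by the first HN factor of $G\otimes L$. The second inequality of (6.1), applied to $G$, gives a contradiction in the same way. ∎

**Proof of Theorem C, and of Theorem A for abelian varieties.**

*Uniqueness.* Suppose $\sigma,\sigma'\in\operatorname{Stab}^\circ(A)$ have the same charge and the same phase of skyscrapers. By Propositions 6.1 and 2.6, $[k]^\sharp\sigma=[k]^\sharp\sigma'$ for large $k$. Hence $\sigma=\sigma'$. This is part 1.

Let $\Omega$ be the open set of charges of $\operatorname{Stab}^\circ(A)$. As in Section 3, $\operatorname{Stab}^\circ(A)$ is the space of pairs consisting of $Z\in\Omega$ and a phase for $Z(\mathcal O_x)$, and $(\dagger)$ holds for $\Omega$.

*Real symmetries.* Let $\Gamma_0\subset\mathrm{GL}(\mathcal N(A)_{\mathbb R})$ be generated by positive scalars, twists by line bundles, and $f_*$ for isogenies $f$. Let $g\in\Gamma_0$ and $Z\in\Omega$. Then $Z\circ g\in\Omega$, and $g$ sends $(Z\circ g)$-semistable classes to positive multiples of $Z$-semistable classes. So $c(Z\circ g)\le\|g^{-1}\|\,c(Z)$. By $(\dagger)$, the closure $\Gamma$ of $\Gamma_0$ preserves $\Omega$.

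By density, $\Gamma$ contains $f^*$ for all $f\in(\operatorname{End}A\otimes\mathbb R)^\times$. Conjugating twists by $[k]^*$ shows that it also contains $e^B$ for all $B\in\mathrm{NS}(A)_{\mathbb R}$.

*Existence.* By Theorem B, $Z_p\in\Omega$ for all $p\in\mathcal R_d$. Real scalars $f$ dilate the roots of $p$, so $Z_p\in\Omega$ for all $p\in\mathcal R_0$. By part 1 these stability conditions, normalized so that skyscrapers have phase $1$, form a standard family. This completes the proof of Theorem A.

In particular $Z_{iH}\in\Omega$. The group $(\operatorname{End}A\otimes\mathbb R)^\times$ acts transitively on the ample cone [Mu, §21]. Hence $Z_{B+i\omega}\in\Omega$ for all $B$ and $\omega$. This is part 3.

*An imaginary flow.* Let $\sigma=(Z,\mathcal P)\in\operatorname{Stab}^\circ(A)$ and $0\ne E\in\mathcal P(\phi)$. For $s=1/k^2$ put
$$\sigma_s=[k]_\sharp\big(([k]^\sharp\sigma)\otimes\mathcal O(-H)\big).$$
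After dividing by $k^{2n}$, its charge is $Z\circ e^{sH}$. The phase of skyscrapers is unchanged, so $\sigma_s\to\sigma$ by part 1. By Lemma 2.4, $E\in\mathcal P_s(\geq\phi)$. So $\operatorname{Im}(Z(e^{sH}E)/Z(E))\geq0$ for large $k$. Dividing by $s$ and passing to the limit gives
$$\operatorname{Im}\big(Z(HE)/Z(E)\big)\geq0.$$
Along the path $Z_t=Z\circ e^{-itH}$, this says that $\operatorname{Re}(\dot Z_t/Z_t)\geq0$ on semistable objects. By Lemma 2.1(a) masses do not decrease, so support constants do not increase. Hence $Z\circ e^{-itH}\in\Omega$ for all $t\geq0$.

*Contractibility.* Write charges as $-\int\alpha\cdot\mathrm{ch}$, where $\alpha=\sum\alpha_k$ and $\alpha_k$ has codimension $k$. Then $\operatorname{Stab}^\circ(A)\cong\mathbb C\times\Omega_1$, where $\Omega_1\subset\Omega$ is given by $\alpha_0=1$. Consider the homotopy
$$\alpha\longmapsto e^{-i(1-s)H}\sum_ks^k\alpha_k,\qquad0\le s\le1.$$
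For $s>0$ it preserves $\Omega_1$, by the real symmetries and the flow. It is the identity for $s=1$ and the constant map to $Z_{iH}$ for $s=0$. So $\operatorname{Stab}^\circ(A)$ is contractible. It is a union of components, hence a single component. Mass-Hom bounds are invariant under equivalences. This is part 2.

*The polarized component.* Suppose $Z_p\in\Omega$. Since $Z_p(\mathcal O_x)\neq0$, we have $\deg p=n$. If $\operatorname{Im}w\le0$, then $Z_p\circ e^{wH}\in\Omega$. Its value on the stable object $\mathcal O_A$ is $p(w)$, so $p(w)\neq0$. Thus $p\in\mathcal R_0$.

The stability conditions for $\Lambda_H$ with a mass-Hom bound therefore form the connected space $\mathbb C\times\operatorname{Sym}^n\mathbb H$. They also form a union of components. This is part 4.

*Fourier–Mukai transforms.* By [Pi, Lemma 4.1], $Z_{-D+u\ell}\circ\Phi^{-1}$ is a positive multiple of $u^nZ_{D'-\ell'/u}$. By parts 1 and 2, the formula in part 5 holds after adding an even integer $2j$ to the phase on the right. By continuity, $j$ is independent of $u$.

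The vector bundle $V=\Phi(\mathcal O_x)$ admits nonzero maps $V\to\mathcal O_{x'}$ and $\mathcal O_{x'}\to V[n]$. So its phase $1-\frac n\pi\arg u+2j$ lies in $[1-n,1]$. Letting $\arg u$ tend to $0$ and to $\pi$ gives $j=0$. ∎

## 7. The tilts proposed in [Pi]

Conjecture 2.3 of [Pi] starts from $\mathcal A^{(1)}=\operatorname{Coh}X$. It asserts that
$$Z^{(k)}=-i^{n-k}\int e^{-B-i\omega}\mathrm{ch}_{\le k}$$
is a very weak stability condition on $\mathcal A^{(k)}$, and defines $\mathcal A^{(k+1)}$ as its tilt at slope $0$.

**Proposition 7.1.** *This fails on every abelian variety of dimension $n\geq25$, for $B=0$ and $\omega=aH$ with $a\gg0$.*

*Proof.* Suppose it holds. By induction on $k$, a nonzero object of $\mathcal A^{(k)}$ has nonzero Chern character. Otherwise its two cohomology objects in $\mathcal A^{(k-1)}$ would have equal classes, while lying on opposite sides of the torsion pair.

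All hearts and HN filtrations are invariant under translations and $\operatorname{Pic}^0$. So if $F$ is an HN factor of a shifted line bundle $L$, then $F\otimes L^{-1}$ is translation invariant. Thus $\mathrm{ch}(F)$ is a nonzero multiple of $\mathrm{ch}(L)$. By induction, every line bundle is, up to shift, a semistable object of each $\mathcal A^{(k)}$.

The slope of a line bundle of class $t\omega$ with respect to $Z^{(5)}$ is $q_5(t)/q_4(t)$, where
$$q_4=1-\tbinom n2t^2+\tbinom n4t^4,\qquad q_5=nt-\tbinom n3t^3+\tbinom n5t^5.$$
For $n\geq25$ we have $\binom n3^2<4n\binom n5$, so $q_5(t)>0$ for $t>0$. On the other hand, $q_4$ has a largest real root $t_*>0$.

Hence the slope is strictly decreasing on a short interval to the right of $t_*$. After shrinking the interval, the shift that puts these line bundles in $\mathcal A^{(5)}$ is constant on it. For $a\gg0$ the interval contains two points $j/a$ and $(j+1)/a$. A nonzero map $\mathcal O(jH)\to\mathcal O((j+1)H)$ then contradicts semistability. ∎
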